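# Quantum cohomology of Nakajima quiver varieties: the Nekrasov–Shatashvili conjecture, unitarity and semisimplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every quiver we prove that the Gromov–Witten quantum cohomology ring of a Nakajima variety is the Baxter subalgebra of the Maulik–Okounkov Yangian. This is Conjecture 1 of Maulik and Okounkov. We also prove that the ring is rational in the Kähler parameters, invariant under flops, and generically semisimple. Semisimplicity comes from a positive definite Hermitian form for which stable envelopes are unitary. Finally, we show that divisors need not generate the ring, which answers Question 1 of Maulik and Okounkov. They do generate it for Hilbert schemes of $A_n$ surfaces, as conjectured by Maulik and Oblomkov.

## 1. Introduction

Following Nekrasov and Shatashvili [NS], Maulik and Okounkov conjectured that the operators of quantum multiplication on a Nakajima variety form the Baxter (or Bethe) subalgebra of their Yangian [MO, Conjecture 1]. They also conjectured that the quantum product is rational [MO, §1.1.2]. They proved both statements for multiplication by divisors and asked whether divisors generate the ring [MO, Question 1]. A positive answer would imply the full conjectures.

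**Previous results.** The quantum groups involved have since been identified with Hall algebras. This is due to Botta–Davison [BD] and Schiffmann–Vasserot [SV] in cohomology, and to Zhu in K-theory. Zhu treated affine type $A$ first, using the monodromy of the quantum connection [Z1], and then all quivers [Z2]. The divisor formula has been extended to critical loci [COZZ].

The whole Gromov–Witten ring was known in cases where divisors generate it. These include $\mathrm{Hilb}(\mathbb C^2)$ [OP], instanton moduli on $\mathbb C^2$ [MO], and cotangent bundles of partial flag varieties [MO, GRTV]. For Hilbert schemes of $A_n$ surfaces, generation was conjectured in [MOb, §6.3]. For the quasimap product, which is defined differently, Bethe ansatz descriptions are in [AO, KPSZ].

Semisimplicity is immediate when the torus fixed points are isolated and the equivariant parameters are generic. Finer results in finite type $A$ are in [MTV, KMR]. For a general quiver the fixed points are not isolated.

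**New results.** Let $Q$ be any finite quiver, with loops and multiple edges allowed. Let $X=\mathcal M_\theta(v,w)$ be a nonempty Nakajima variety with $\theta$ generic. It carries an action of $T=A\times\mathbb C^*$, where $A$ is the edge and framing torus and $\mathbb C^*$ scales all linear maps with weight one. Write $t=(a,\eta)\in\operatorname{Lie}T$ and $\Bbbk=\mathbb C(\operatorname{Lie}T)$. Let $z=(z_i)_{i\in Q_0}$ be the Kähler parameters. The small quantum product $*$ includes the sign modification of [MO]. Further conventions are in §2.

**Theorem A.**

1. The structure constants of $*$ are rational functions of $(t,z)$.
2. Let $\theta=\theta_+=(1,\dots,1)$. Every transfer matrix of the Maulik–Okounkov Yangian acts on $H_T(X)$ as an operator of quantum multiplication. Their coefficients generate the algebra of all such operators over $\Bbbk[[z]]$.
3. For generic $\theta,\theta'$, the flop correspondence is an isomorphism of Frobenius algebras over $\Bbbk(z)$ between the quantum cohomologies of $\mathcal M_\theta(v,w)$ and $\mathcal M_{\theta'}(v,w)$.

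Call $t$ *unitary* if $a$ is purely imaginary and $\eta>0$. Call $z$ unitary if all $|z_i|=1$.

**Theorem B.** Let $t$ be unitary. The specialization $H_t(X)$ of $H_T(X)$ has a canonical positive definite Hermitian form, for which the stable envelopes attached to splittings of the framing are unitary.

The product $*$ is regular at $(t,z)$ for a dense open set of unitary $z$. At every unitary $z$ where it is regular, the algebra of quantum multiplication operators is closed under adjoints. It is therefore semisimple and has simple spectrum.

In particular, the equivariant quantum cohomology of every Nakajima variety is generically semisimple. Taking $a=0$, this holds even if one is equivariant only for $\mathbb C^*$.

**Theorem C.**

1. For the affine $A_1$ quiver with $v=(2,2)$, $w=(2,0)$ and $\theta=\theta_+$, divisors do not generate the quantum cohomology over $\Bbbk(z)$. Thus Question 1 of [MO] has a negative answer.
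2. Let $\mathcal A_n$ be the minimal resolution of $\mathbb C^2/\mathbb Z_{n+1}$. For all $m,n$, the operators of quantum multiplication by divisors on $\mathrm{Hilb}^m(\mathcal A_n)$ have simple joint spectrum. Thus the generation conjecture of [MOb] holds.

Part 2 makes unconditional the results proved under that conjecture, such as the full Gromov–Witten/Hilbert correspondence in [Ma, §4.5].

**Method.** We replace divisors by Seidel operators. These are unitary (§3), and they generate the ring when the framing is large (§4). A dimension count recovers any framing as a limit of large ones (§§5–6).

Deducing simple spectrum from a cyclic vector and a positive form is an idea from work on Bethe algebras, for example [FFR]. Our positivity comes from [dCM], in the spirit of Williamson's local Hodge theory [Wi]. The localization sum in §5 is organized as in the work of Givental and Brown [Br].

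## 2. Conventions and quoted results

Cohomology has complex coefficients unless stated otherwise, and dimensions are complex. We write $|v|=\sum v_i$ and $\hbar=2\eta$.

A framed representation consists of maps $B_e,B_{\bar e}$ along the edges and maps $I_i:W_i\to V_i$, $J_i:V_i\to W_i$. The moment map for $G=\prod GL(V_i)$ is $\mu=\sum_e[B_e,B_{\bar e}]+IJ$. Put
$$X=\mu^{-1}(0)/\!\!/_\theta G,\qquad \pi:X\to X_0=\mu^{-1}(0)/\!\!/G .$$
For $\theta_+$, stability means that the image of $I$ generates $V$.

We call $\theta$ generic if all $\theta_i\ne0$ and $\theta\cdot d\neq0$ for $0<d\le v$. Let $\Lambda\subset\mathbb Z^{Q_0}$ be the monoid dual to the chamber of $\theta$. Degrees $d=(\deg V_i)$ of curves lie in $\Lambda$. For $\theta_+$ we have $\Lambda=\mathbb N^{Q_0}$.

Let $(\ ,\ )$ be the equivariant Poincaré pairing. Let $\kappa_X=c_1(T^{1/2}X)\bmod 2$, where $T^{1/2}X$ is the polarization given by the orientation of $Q$. The modified quantum product is defined by
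$$(\alpha*\beta,\gamma)=\langle\alpha,\beta,\gamma\rangle^X:=\sum_d(-1)^{\kappa_X\cdot d}z^d\langle\alpha,\beta,\gamma\rangle^X_{0,3,d}.$$
Evaluation maps are proper, so $*$ is defined on $H_T(X)[[\Lambda]]$. An operator $L$ that commutes with all quantum multiplications is itself quantum multiplication by $L(1)$.

A splitting $W=W'\oplus W''$ defines a cocharacter $\sigma$ scaling $W'$. The components of $X^\sigma$ are the products $F=\mathcal M_\theta(v',w')\times\mathcal M_\theta(v'',w'')$ with $v'+v''=v$. The normal bundle is $N_F=N_+\oplus N_-$, where $N_\pm$ has $\sigma$-weight $\pm1$ and rank $c_F=\frac12\operatorname{codim}F$. Let $u$ be the equivariant parameter of $\sigma$.

We use the following known results.

**(F1)** The variety $X$ is a symplectic resolution of its affinization [BL, §2.1], so $\pi$ is semismall onto its image [Ka, Lemma 2.11]. The same holds for each $F$. Hence, for any two of these varieties, with any generic stabilities,
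$$\dim F\times_{X_0}F'\le\tfrac12(\dim F+\dim F').$$
Put $Z_\pm=\{(x,y)\in X\times F:\lim_{s\to0}\sigma(s)^{\pm1}\pi(x)=\pi(y)\}$. This is a union of affine bundles of rank $c_{F'}$ over the sets $F'\times_{X_0}F$. Therefore $\dim Z_\pm\le\frac12(\dim X+\dim F)$.

**(F2)** The Chern classes of the $V_i$ generate $H^*(X)$ [MN]. Hence $H_T(X)$ is free over $H_T(\mathrm{pt})$ and is generated by these classes.

**(F3)** [MO, Chapters 3 and 4.] The stable envelopes $\mathrm{Stab}_\pm:H_T(X^\sigma)\to H_T(X)$ are given by Lagrangian cycles in $Z_\pm$ supported on the full attracting sets. Their diagonal restrictions are $e(N_\mp)$ up to sign. For $\alpha=(\alpha_F)$ independent of $u$,
$$\mathrm{Stab}_\pm(\alpha)|_F=\varepsilon_Fu^{c_F}\alpha_F+O(u^{c_F-1}),\tag{2.1}$$
where the sign $\varepsilon_F$ depends only on the dimension vectors. Moreover,
$$(\mathrm{Stab}_+\alpha,\mathrm{Stab}_-\beta)=\sum_F(-1)^{c_F}(\alpha_F,\beta_F).\tag{2.2}$$
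Up to sign, these cycles are the specializations of the attracting correspondences in an affine deformation of $X$ [MO, §3.7].

The matrices $R=\mathrm{Stab}_-^{-1}\mathrm{Stab}_+$ satisfy the Yang–Baxter equation and $R(\infty)=1$. After conjugation by $\mathrm{Stab}_+$ they satisfy $R_{0,(12)}=R_{02}R_{01}$.

**(F4)** The operator
$$K_\sigma=\mathrm{Stab}_+\circ z^{v'}\circ\mathrm{Stab}_-^{-1}$$
is an operator of quantum multiplication, after localization and inversion of the $z_i$. Up to a scalar it is the Seidel operator of $\sigma$, that is, the shift operator at zero loop rotation [MO, Chapters 8 and 9; summarized in §1.4].

**(F5)** For $d\neq0$ one has $[\overline M_{0,r}(X,d)]^{\rm vir}=\pm\hbar\,[\overline M_{0,r}(X,d)]^{\rm red}$ in nonlocalized equivariant homology [BMO, §2].

Finally, put $H(w)=\bigoplus_vH_T(\mathcal M_{\theta_+}(v,w))$. The *transfer matrices* on $H(w)$ are
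$$\mathcal T_{w_0}(u_0)=\operatorname{tr}_{H(w_0)}\big(z^{v_0}R_{H(w_0),H(w)}(u_0)\big).$$
They are formal power series in $z$. Their coefficients at $u_0=\infty$ generate the Baxter algebra.

## 3. A positive Hermitian form

### 3.1. Flops and transposition

Consider the smooth family over $\mathbb C$ with fibres $X_\zeta=\mu^{-1}(\zeta\cdot\mathrm{id})/\!\!/_\theta G$.

Suppose $\zeta\ne0$. Taking the trace of $\mu$ shows that a $B$-invariant graded subspace of $\ker J$ is zero, and that one containing $\operatorname{im}I$ is all of $V$. So every point is stable for every $\theta$. Thus $X_\zeta$ is affine and independent of $\theta$. Specializing its diagonal to $\zeta=0$ gives the *flop correspondence*
$$\Phi\subset\mathcal M_{\theta'}(v,w)\times_{X_0}\mathcal M_\theta(v,w).$$

Choose bases of $V$ and $W$, the latter consisting of weight vectors. Transposition
$$\tau(B_e,B_{\bar e},I,J)=(B_{\bar e}^{\,\mathsf t},B_e^{\,\mathsf t},J^{\mathsf t},I^{\mathsf t})$$
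satisfies $\mu\circ\tau=\mu^{\mathsf t}$. It induces involutions of the affine quotient $X_0$ and of $X_\zeta$ for $\zeta\neq0$, with $\tau^*V_i=V_i^*$. It commutes with $\mathbb C^*$ and inverts $A$.

Specializing the graph of $\tau$ gives a cycle $P\subset X\times X$, supported on $\{\pi(x)=\tau\pi(y)\}$. It defines a real, degree-preserving operator on $H_T(X)$. This operator is semilinear for $\iota(a,\eta)=(-a,\eta)$. On $X^\sigma$ we write $\Phi$ and $P$ for $\Phi\otimes\Phi$ and $P\otimes P$.

**Lemma 3.1.**

1. $\Phi$ is an invertible isometry, $\Phi(1)=1$, and $\Phi\,\mathrm{Stab}_\pm=\mathrm{Stab}_\pm\Phi$.
2. $P^2=1$ and $(P\alpha,P\beta)=\iota(\alpha,\beta)$. Also $P\,\mathrm{Stab}_\pm=\mathrm{Stab}_\mp P$, up to a sign on each component of $X^\sigma$.
3. $P$ acts on the ordinary cohomology $H^{2j}(X)$ by $(-1)^j$.

*Proof.* On $X_\zeta$ with $\zeta\ne0$, the correspondences are graphs of isomorphisms, so their transposes are their inverses. The involution $\tau$ exchanges the attracting sets of $\sigma$ and $\sigma^{-1}$. Thus all the identities between correspondences hold for $\zeta\neq0$.

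Specialization commutes with composition of correspondences and with Chern classes [Fu, §§10.1, 20.3]. By (F3), the identities hold at $\zeta=0$ in the ordinary Borel–Moore homology of their supports. These supports are fibre products over $X_0$ or the sets $Z_\pm$, possibly twisted by $\tau$. By (F1) the classes lie in top degree, where equivariant and ordinary homology agree. So the identities hold equivariantly.

Specialization also gives $\Phi(1)=1$. In ordinary cohomology it gives $P(f(V))=f(V^*)$ for every characteristic class $f$. With (F2) this proves part 3. ∎

### 3.2. Positivity

Let $t$ be unitary. Its weights on the positive-degree part of $\mathbb C[X_0]$ have nonzero real part, so its fixed locus in $X$ is proper. By localization, the Poincaré pairing is regular and nondegenerate on $H_t(X)$.

Since $\bar t=\iota(t)$, the map $\beta\mapsto P\bar\beta$ descends to an antilinear involution of $H_t(X)$. Define
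$$h(\alpha,\beta)=(\alpha,P\bar\beta)\big|_t .$$
By Lemma 3.1(2), this is a nondegenerate Hermitian form.

**Theorem 3.2.** The form $h$ is positive definite.

*Proof.* The set of unitary $t$ is connected and $h$ is nondegenerate on it. So it suffices to treat $t=(0,1)$. Use real coefficients. Let $\dim X=2n$ and $L=\pi^{-1}(0)$, so that $\dim L\le n$.

Put $H=H^*_{\mathbb C^*}(X)/(\eta-1)$. The group $H^{2j}_{\mathbb C^*}(X)$ injects into $H$; call its image $H_{\le j}$. Then $H_{\le j}/H_{\le j-1}=H^{2j}(X)$. Since $X$ retracts to $L$, we have $H_{\le n}=H$.

Let $\mathbb C^*$ act on $\mathbb C$ with weight one, and consider the projective orbifold
$$\overline X=\big[\big((X\times\mathbb C)\setminus(L\times0)\big)/\mathbb C^*\big].$$
The removed set has codimension at least $n+1$. Hence
$$H^{2j}(\overline X)=H^{2j}_{\mathbb C^*}(X)\qquad(j\le n).$$
Thus $H=H^{2n}(\overline X)$ and $H_{\le j}=\eta^{n-j}H^{2j}(\overline X)$. By (F2), all these classes are combinations of algebraic classes.

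The pairing on $H$ is the intersection form of $\overline X$. To see this, take $\gamma\in H^{4n}_{\mathbb C^*}(X)$ and let $(\mathbb C^*)^2$ act factorwise on $X\times\mathbb C$. Then $\gamma$ defines a class on $\overline X$ that is equivariant for the residual $\mathbb C^*$. On the divisor at infinity it is an ordinary class of degree $4n$, hence zero. Localization now gives $\int_{\overline X}\gamma=\int_X\gamma$.

The map $\overline X\to\operatorname{Proj}\mathbb C[X_0\times\mathbb C]$ is semismall, and $\eta$ is the pullback of an ample class. On a smooth projective variety, the pullback of an ample class by a semismall map satisfies hard Lefschetz and the Hodge–Riemann relations [dCM, §2.3].

This extends to our orbifold. By [KV, Theorem 1], there is a finite flat cover $Y\to\overline X$ with $Y$ smooth and projective. The composite map from $Y$ is still semismall. Since $H^*(\overline X)$ injects into $H^*(Y)$ and satisfies Poincaré duality, both statements descend to $\overline X$.

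We obtain an orthogonal decomposition
$$H=\bigoplus_{j=0}^nH_j,\qquad H_j=\eta^{n-j}H^{2j}_{\rm prim}(\overline X)=H_{\le j}\cap H_{\le j-1}^\perp,$$
and $(-1)^j(\ ,\ )$ is positive definite on $H_j$.

The operator $P$ preserves the filtration and the pairing, so it preserves each $H_j$. By Lemma 3.1(3), it acts on $H_j$ by $(-1)^j$. Therefore $(\alpha,P\alpha)>0$ for $\alpha\ne0$. ∎

Give $H_t(X^\sigma)$ the orthogonal sum of the tensor product forms.

**Corollary 3.3.** For unitary $t$, the maps $\mathrm{Stab}_\pm$ are unitary. If $z$ is also unitary, then $K_\sigma$ is unitary.

*Proof.* By Lemma 3.1(2) and (2.2), different components have orthogonal images. On each component $h(\mathrm{Stab}_\pm\alpha,\mathrm{Stab}_\pm\beta)$ equals $h(\alpha,\beta)$ up to a fixed sign. Positivity forces this sign to be $+$. The source and target have equal dimension, so $\mathrm{Stab}_\pm$ is unitary. Then $K_\sigma$ is a product of three unitary maps. ∎

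## 4. Large framing

For each basis line $W_j\subset W$, let $a_j$ be its weight. Let $K_j$ be the operator of (F4) for $W'=W_j$, and let $\mathfrak B$ be the $\Bbbk(z)$-algebra generated by the $K_j$. It is commutative by (F4).

**Proposition 4.1.** If $w_i\ge4|v|$ for all $i$, then $1$ is a cyclic vector for $\mathfrak B$ in $H_T(X)\otimes\Bbbk(z)$. Consequently $\mathfrak B$ is its own commutant, also after any extension of scalars.

*Proof.* The flop intertwines the $K_j$ and fixes $1$, so we may assume $\theta=\theta_+$. Then $K_j$ is polynomial in $z$, and $K_j|_{z=0}$ is cup product with a class $k_j$. It suffices to show that the $k_j$ generate the ring $\mathcal R=H_T(X)\otimes\Bbbk$.

Suppose $W_j$ sits at the vertex $i$. Let $F^j$ be the fixed component with $v'=0$. Its attracting set is the closed subvariety $\{I|_{W_j}=0\}$. So its stable envelope vanishes on all other components. By (2.2), the $F^j$-component of $\mathrm{Stab}_-^{-1}\gamma$ is then $\pm\gamma|_{F^j}/e(N_+)$.

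Here $N_+=\operatorname{Hom}(V_i,W_j)$ and $N_-=\operatorname{Hom}(W_j,V_i)$, each with scaling weight $\eta$. Put $f_i(s)=\prod_x(s-x)$, the product over the Chern roots of $V_i$. We obtain
$$k_j|_{F^j}=\frac{f_i(a_j-\eta)}{f_i(a_j+\eta)}.\tag{4.1}$$

We use an elementary fact about polynomials over $\Bbbk$.

$(\star)$ *Let $f$ be monic of degree $r$, and let $\deg g\le r$. If $g(s-\eta)f(s+\eta)-f(s-\eta)g(s+\eta)$ has $2r$ distinct zeros, then $g$ is a constant multiple of $f$.*

Indeed, this polynomial has degree less than $2r$, so it vanishes. Then $g/f$ is a periodic rational function, hence constant.

Now $\mathcal R=\prod_Z\mathcal R_Z$, where $Z$ runs over the components of $X^T$. Each $\mathcal R_Z$ is a local Artin ring with residue field $\Bbbk$. At a $T$-fixed point, $V$ splits into summands indexed by the lines $W_j$. Hence $Z\subset F^j$ for all but at most $|v|$ indices $j$. Given $Z$ and $Z'$, formula (4.1) therefore holds on both for at least $2|v|$ indices $j$ at each vertex.

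Suppose every $k_j$ has the same residue on $Z$ and $Z'$. By $(\star)$, every $f_i$ has the same residue on $Z$ and $Z'$. Then $Z=Z'$ by (F2). So the subalgebra generated by the $k_j$ contains all the primitive idempotents of $\mathcal R$.

It remains to show that the $k_j$ generate each $\mathcal R_Z$. In that ring, the non-leading coefficients of $f_i$ solve the linear system
$$f_i(a_j-\eta)-k_jf_i(a_j+\eta)=0,$$
where $j$ runs over the indices at $i$ with $Z\subset F^j$. By $(\star)$ with $\deg g<v_i$, the system has full column rank over the residue field. By Cramer's rule, the coefficients of $f_i$ lie in the subalgebra generated by the $k_j$. Now apply (F2). ∎

## 5. Removing the extra framing

Let $X=\mathcal M_\theta(v,w)$ be arbitrary. Put $X'=\mathcal M_\theta(v,w'+w)$, with torus $T'$, and let $\sigma$ scale $W'$. The component $v'=0$ of $(X')^\sigma$ is $X$.

The dimension of $\mathcal M_\theta(v',w')$ is $2v'\cdot w'$ plus a term independent of $w'$. We may therefore choose $w'$ so that
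$$w_i'\ge4|v|\ \text{ for all }i,\qquad c_F<c_X\ \text{ for all }F\ne X.\tag{5.1}$$

Work equivariantly for $T'\times\mathbb C^*$, where the last factor acts through $\sigma$ and has parameter $u$. This amounts to adding $u$ to the weights of $W'$. Put $H^\sigma=H_{T'}((X')^\sigma)$. For $\gamma\in H_{T'}(X)\subset H^\sigma$, define
$$M_\gamma=\varepsilon_X\,u^{-c_X}\;\mathrm{Stab}_+^{-1}\circ\big(\mathrm{Stab}_+(\gamma)*_{X'}\big)\circ\mathrm{Stab}_+ .$$

**Proposition 5.1.** Every $z$-coefficient of $M_\gamma$ is regular at $u=\infty$. The operator $M_\gamma(\infty)$ equals $\gamma*_X$ on the summand $H_{T'}(X)$ of $H^\sigma$ and vanishes on the other summands.

*Proof.* Let $\xi_1,\xi_2,\xi_3$ be classes on $X'$ with $\xi_i|_F=u^{c_F}(\xi_{i,F}+O(u^{-1}))$ for every $F$. We claim that
$$\langle\xi_1,\xi_2,\xi_3\rangle^{X'}=\sum_F(-u)^{c_F}\Big(\langle\xi_{1,F},\xi_{2,F},\xi_{3,F}\rangle^F+O(u^{-1})\Big).\tag{5.2}$$
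The proposition follows by applying (5.2) to $\mathrm{Stab}_+\gamma$, $\mathrm{Stab}_+\alpha$ and $\mathrm{Stab}_-\beta$, and using (2.1), (2.2) and (5.1).

We prove (5.2) by virtual localization for $\sigma$ [GP]. All classes are expanded as Laurent series in $u^{-1}$ with $T'$-equivariant coefficients. Write $D=\dim X'$ and $q^d=(-1)^{\kappa_{X'}\cdot d}z^d$.

*Step 1: the localization sum.* Consider a $\sigma$-fixed three-pointed stable map. Exactly one component of its domain survives stabilization to $\overline M_{0,3}$. This component has at least three special points, so it maps into some $F$. Let $C_0$ be the maximal connected subcurve containing it and mapping into $F$.

The rest of the curve consists of branches attached to $C_0$. Each branch carries at most one marked point. Regard the attaching node as the first marking of the branch. Branches are then parametrized by the connected components $E$ of $\overline M_{0,r}(X',d)^\sigma$, with $r=1,2$ and $d\ne0$, on which the first marking maps to $F$ and has cotangent line of nonzero $\sigma$-weight. Set
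$$\Omega_E(y)=\frac{\mathrm{ev}_1^*e(N_F)}{-y-\psi_1}\cap\frac{[E]^{\rm vir}}{e(N_E^{\rm vir})},$$
and define
$$\mathbf t_F(y)=\sum_{E:\,r=1}q^d\,\mathrm{ev}_{1*}\Omega_E(y),\qquad
\mathbf l_F(\xi;y)=\xi|_F+\sum_{E:\,r=2}q^d\,\mathrm{ev}_{1*}\big(\mathrm{ev}_2^*\xi\cap\Omega_E(y)\big).$$
The factors $e(N_F)$ and $(-y-\psi_1)^{-1}$ account for gluing and smoothing the node. The normalization sequence gives
$$\langle\xi_1,\xi_2,\xi_3\rangle^{X'}=\sum_{F,m,d}\frac{q^d}{m!}\int_{[\overline M_{0,3+m}(F,d)]^{\rm vir}}\frac{\prod_{i\le3}\mathrm{ev}_i^*\mathbf l_F(\xi_i;\psi_i)\,\prod_{i>3}\mathrm{ev}_i^*\mathbf t_F(\psi_i)}{e\big(H^\bullet(C_0,f^*N_F)\big)}.\tag{5.3}$$

*Step 2: the dimension of a branch class.* The space $\overline M_{0,r}(X',d)$ has virtual dimension $D-3+r$. The class $[E]^{\rm vir}/e(N_E^{\rm vir})$ is the $E$-component of its virtual class under the localization isomorphism. That isomorphism inverts only weights that involve $u$. So (F5) gives
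$$\Omega_E(y)=\hbar\sum_{k\ge0}\sum_l y^ku^l\,\omega_{k,l},$$
where $\omega_{k,l}$ is a nonlocalized $T'$-equivariant Borel–Moore class on $E$. By homogeneity,
$$\dim\omega_{k,l}=D-1+r-2c_F+k+l.\tag{5.4}$$
Equivariant Borel–Moore homology vanishes above the dimension of the space.

*Step 3: unmarked branches.* For $r=1$, push forward along the proper map $\mathrm{ev}_1:E\to F$. Since $\dim F=D-2c_F$, only terms with $k+l\le0$ survive. The term with $k=l=0$ is a multiple of $[F]$. Hence
$$\mathbf t_F(y)=\hbar\,b_F(z)\cdot1+O(u^{-1})$$
for a scalar series $b_F$ without constant term.

*Step 4: marked branches.* For $r=2$, suppose the second marking maps to $F'$. Push forward along the proper map $E\to F\times_{X'_0}F'$. By (F1), the target has dimension at most $D-c_F-c_{F'}$. By (5.4), only terms with $k+l\le c_F-c_{F'}-1$ survive. Since $\xi_i|_{F'}=O(u^{c_{F'}})$, we get
$$\mathbf l_F(\xi_i;y)=u^{c_F}\big(\xi_{i,F}+O(u^{-1})\big).$$

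*Step 5: the central curve.* Let $\delta=c_1(N_+)\cdot d$. By Riemann–Roch, $H^\bullet(C_0,f^*N_\pm)$ has rank $c_F\pm\delta$. So the denominator in (5.3) is
$$(-1)^{c_F+\delta}u^{2c_F}\big(1+O(u^{-1})\big).$$
We have $\kappa_{X'}|_F=\kappa_F+c_1(N_+)\bmod2$. Hence $(-1)^\delta q^d=(-1)^{\kappa_F\cdot d}z^d$.

Substitute Steps 3–5 into (5.3). The leading terms with $m>0$ have only primary insertions, one of which is $1$. They vanish by the string equation. The terms with $m=0$ give (5.2). ∎

## 6. Proofs of Theorems A and B

Keep the notation of §5. Put $\Bbbk'=\mathbb C(\operatorname{Lie}T')$ and $\mathbb K=\operatorname{Frac}\Bbbk'[[\Lambda]]$. Conjugate the algebra of Proposition 4.1 for $X'$ by $\mathrm{Stab}_+$. This gives a commutative algebra
$$\mathfrak B'\subset\operatorname{End}(H^\sigma)\otimes\Bbbk'(z,u).$$

Let $\mathfrak B_\infty$ be the set of values at $u=\infty$ of the elements of $\mathfrak B'$ that are regular there. It is a commutative $\Bbbk'(z)$-algebra. Since the local ring at $u=\infty$ is a discrete valuation ring, $\mathfrak B'$ has a basis that is regular at $\infty$ and whose values form a basis of $\mathfrak B_\infty$.

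By Proposition 5.1, $M_\gamma$ has entries in $\mathbb K[[u^{-1}]]$. By (F4), it commutes with the generators of $\mathfrak B'$. By Proposition 4.1, it therefore lies in $\mathfrak B'\otimes\mathbb K((u^{-1}))$. Its coordinates in the basis above are regular at $\infty$, so
$$M_\gamma(\infty)\in\mathfrak B_\infty\otimes\mathbb K.$$

The operator $M_1(\infty)$ is the projector onto $H_{T'}(X)$. Hence $\mathfrak B_\infty$ is block diagonal with respect to this summand and the sum of the others. Let $\mathfrak B_X$ be its restriction to $H_{T'}(X)$. Then $\mathfrak B_X\otimes\mathbb K$ is commutative and contains every $\gamma*$. Since the quantum multiplications are their own commutant,
$$\mathfrak B_X\otimes\mathbb K=\{\gamma*\ :\ \gamma\in H_T(X)\otimes\mathbb K\}.\tag{6.1}$$

**Proof of A(1).** By (6.1), evaluation at $1$ is an isomorphism $\mathfrak B_X\to H_T(X)\otimes\Bbbk'(z)$, with inverse $\gamma\mapsto\gamma*$. So each structure constant $f$ lies in $\Bbbk'(z)$. The series $f$ has coefficients in $\Bbbk$. A relation $gf=p$ with polynomials $g,p$ is a $\Bbbk$-linear condition on their coefficients. Hence $f\in\Bbbk(z)$. ∎

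**Proof of A(3).** By Lemma 3.1, the flop intertwines the $K_j$ and $\mathrm{Stab}_+$. It therefore intertwines the algebras $\mathfrak B'$, $\mathfrak B_\infty$ and $\mathfrak B_X$ for $\theta$ and $\theta'$. Since $\Phi(1)=1$, we get $\Phi\,(\gamma*)\,\Phi^{-1}=\Phi(\gamma)*$. Finally, $\Phi$ is an isometry. ∎

**Proof of A(2).** Adjoin the auxiliary equivariant parameters to the ground field. Consider any splitting of the framing into factors $1$ and $2$. Write $Z_k=z^{v_k}$ for the twist on the $k$-th tensor factor, where $k=0$ is the auxiliary one.

After conjugation by $\mathrm{Stab}_+$, the operator $K_\sigma$ becomes $Z_1R_{12}$, and a transfer matrix becomes $\operatorname{tr}_0(Z_0R_{02}R_{01})$. The Yang–Baxter equation and the relation $[Z_0Z_1,R_{01}]=0$ give
$$\begin{aligned}
Z_1R_{12}\operatorname{tr}_0(Z_0R_{02}R_{01})&=\operatorname{tr}_0(Z_0Z_1R_{01}R_{02})\,R_{12}\\
&=\operatorname{tr}_0(R_{01}Z_0R_{02})\,Z_1R_{12}\\
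&=\operatorname{tr}_0(Z_0R_{02}R_{01})\,Z_1R_{12}.
\end{aligned}$$
So the transfer matrices of $X'$ commute with every $K_j$. After conjugation by $\mathrm{Stab}_+$ they commute with $\mathfrak B'$, and hence with every $M_\gamma$.

Now take the factors $1$ and $2$ to be $H(w')$ and $H(w)$. As $u\to\infty$ we have $R_{01}\to1$. So the transfer matrix of $X'$ tends to $1\otimes\mathcal T_{w_0}(u_0)$, coefficientwise in $z$. By Proposition 5.1, $\mathcal T_{w_0}(u_0)$ commutes with every $\gamma*_X$. It is therefore an operator of quantum multiplication.

Let $w_0$ be one-dimensional and supported at the vertex $i$. At $z=0$ the transfer matrix is the vacuum matrix element of $R$. By the computation giving (4.1), this is cup product with $f_i(u_0-\eta)/f_i(u_0+\eta)$. The coefficient of $u_0^{-k-1}$ in its logarithm is $-2\eta\sum_xx^k$ plus lower power sums. By (F2), these coefficients generate $H_T(X)\otimes\Bbbk$ as $i$ varies. Nakayama's lemma gives generation over $\Bbbk[[z]]$. ∎

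**Proof of Theorem B.** The first assertion is Theorem 3.2 together with Corollary 3.3.

The unitary locus is Zariski dense. On it, complex conjugation agrees with the algebraic involution
$$(a,\eta,u,z)\mapsto(-a,\eta,-u,z^{-1}),$$
and the Gram matrix of $h$ is rational in the parameters. So taking Hermitian adjoints extends to an operation $\dagger$ on matrices of rational functions.

By Corollary 3.3, $\dagger$ sends each generator of $\mathfrak B'$ to its inverse. A finite-dimensional matrix algebra contains the inverses of its invertible elements, so $\mathfrak B'$ is $\dagger$-stable.

The Gram matrix on $H^\sigma$ is block diagonal and independent of $u$. Thus $\dagger$ preserves regularity at $u=\infty$ and commutes with evaluation there. Hence $\mathfrak B_\infty$ and $\mathfrak B_X$ are $\dagger$-stable. By (6.1),
$$[(\alpha*)^\dagger,\beta*]=0\qquad\text{for all }\alpha,\beta\in H_T(X).$$

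This identity specializes at every unitary $(t,z)$ where $*$ is regular. At such a point the quantum multiplications form a commutative algebra of operators on a Hilbert space, closed under adjoints. This algebra is semisimple. It acts by its regular representation, so its spectrum is simple.

Finally, fix $t$. A structure constant is a rational function that lies in the completed local ring of $\operatorname{Lie}T\times\operatorname{Spec}\mathbb C[\Lambda]$ at $(t,0)$. By faithful flatness of completion, it is regular at $(t,0)$. So $*$ is regular at $(t,z)$ for $z$ in a nonempty Zariski open set. This set meets the compact torus in a dense open subset. ∎

## 7. Divisors need not generate

We prove Theorem C(1). Orient both edges of the affine $A_1$ quiver from $0$ to $1$, and put $E=V_0\otimes\mathbb C^2$. A representation consists of maps $C:E\to V_1$ and $D:V_1\to E$, together with $I,J$ at the vertex $0$. The moment map equations are
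$$CD=0,\qquad \operatorname{tr}_{\mathbb C^2}(DC)=IJ.$$

Stability forces $C$ to be surjective. Modulo $GL(V_1)$, the pair $(C,D)$ is then equivalent to the pair $(U,N)=(\ker C,DC)$. Here $U\subset E$ is a plane and $\operatorname{im}N\subset U\subset\ker N$. The remaining stability condition is that no proper subspace $S\subset V_0$ contains $\operatorname{im}I$ and has $S\otimes\mathbb C^2$ invariant under $N$.

Since $\dim V_0=2$, the space $E$ has a canonical nondegenerate symmetric form with values in $\mathcal L=\det V_0\otimes\det\mathbb C^2$. Let $N^*$ be the adjoint of $N$, and define
$$s(U,N,I,J)=(U^\perp,-N^*,I,J).$$
We check that $s$ is an involution of $X$.

- We have $\operatorname{im}N^*\subset U^\perp\subset\ker N^*$.
- On each two-dimensional tensor factor, the adjoint is $g\mapsto\operatorname{tr}(g)-g$. Since $\operatorname{tr}N=0$, this gives $\operatorname{tr}_{\mathbb C^2}(-N^*)=\operatorname{tr}_{\mathbb C^2}N$. So the moment map equation is preserved.
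- For a line $S\subset V_0$, the plane $S\otimes\mathbb C^2$ equals its own orthogonal complement. It is therefore $N$-invariant if and only if it is $N^*$-invariant. So stability is preserved.
- The groups $GL(V_0)$ and $T$ preserve the form up to scale. So $s$ descends to $X$ and commutes with $T$.

We have $s^*V_0=V_0$. Also $E/U^\perp\cong U^*\otimes\mathcal L$ and $\mathcal L^2=\det E$, so $\det(E/U^\perp)\cong\det(E/U)$ equivariantly. By (F2), $s^*$ is the identity on $H_T^2(X)$. Hence $s^*$ is an automorphism of the quantum cohomology ring that fixes every divisor.

However, $s^*\ne1$. Let $w_1,w_2$ and $e_1,e_2$ be weight bases of $W$ and $\mathbb C^2$, with weights $a_1,a_2$ and $t_1,t_2$. Take $I=\mathrm{id}$, $J=0$ and $N=0$. Then $s$ exchanges the two $T$-fixed points
$$U=\langle w_1\otimes e_1,\ w_2\otimes e_2\rangle,\qquad U^\perp=\langle w_1\otimes e_2,\ w_2\otimes e_1\rangle.$$
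The restrictions of $c_2(V_1)$ to these points differ by $\pm(a_1-a_2)(t_1-t_2)$. So $s^*c_2(V_1)\ne c_2(V_1)$, and $c_2(V_1)$ is not in the subalgebra generated by divisors. ∎

## 8. The Maulik–Oblomkov generation conjecture

### 8.1. An irreducibility theorem for $\mathrm{Hilb}^m(\mathbb C^2)$

Let $x,y$ be the torus weights of $\mathbb C^2$. Put $z=-q$ and $\varphi_k=z^k/(1-z^k)$. By [OP, Theorem 1], quantum multiplication by the divisor $D$ is
$$M=M^{\rm cl}+(x+y)\Big(m\varphi_1-\sum_kk\varphi_k\,\alpha_{-k}\alpha_k\Big),$$
where
$$M^{\rm cl}=-(x+y)\sum_k\tfrac{k-1}2\,\alpha_{-k}\alpha_k+\tfrac12\sum_{k,l}\big(xy\,\alpha_{-k}\alpha_{-l}\alpha_{k+l}-\alpha_{-k-l}\alpha_k\alpha_l\big).$$
Here $\alpha_{-k}=p_k$ and $\alpha_k=k\,\partial/\partial p_k$ act on symmetric functions of degree $m$.

After rescaling each $p_k$ by $x$, the fixed point classes are proportional to Jack polynomials with parameter $-x/y$ [OP]. These become the Schur functions $s_\lambda$ at $x+y=0$ and the monomial symmetric functions $\mathsf m_\lambda$ at $y=0$ [Mac, VI.10].

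Normalize $x+y=1$. Let $\mathcal O\subset\mathbb C(x)$ be the ring of functions whose finite poles lie in the open interval $(0,1)$. For $x\notin[0,1]$, no tangent weight at a fixed point vanishes. For $x=0,1$, the weights of the tautological bundle still distinguish the partitions. So restriction to fixed points splits the classical cohomology ring into copies of $\mathcal O$.

Its idempotents lift uniquely to idempotents $e_\lambda(z)$ of the quantum ring over $\mathcal O[[z]]$. Let
$$E_\lambda(x;z)\in\mathcal O[[z]]$$
be the eigenvalue of $M$ on $e_\lambda(z)$. Put $E_\lambda^{+}=E_\lambda-E_\lambda|_{z=0}-m\varphi_1$.

Let $m_k(\lambda)$ be the number of parts of $\lambda$ equal to $k$. Let $h_k(\lambda)$ be the number of its hooks of length $k$.

**Lemma 8.1.** Coefficientwise in $z$,
$$E^{+}_\lambda\big|_{x=1}=-\sum_kk^2\,m_k(\lambda)\,\varphi_k,\qquad\lim_{x\to\infty}E^{+}_\lambda=-\sum_kk\,h_k(\lambda)\,\varphi_k.$$

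*Proof.* At $x=1$ we have $y=0$, and the off-diagonal terms of $M$ in the basis $p_\mu$ only join parts. So $M$ is triangular. Its diagonal entries
$$m\varphi_1-\sum_i\Big(\tbinom{\mu_i}2+\mu_i^2\varphi_{\mu_i}\Big)$$
are pairwise distinct. The eigenvector with label $\mu$ involves only those $p_\nu$ for which $\nu$ is $\mu$ or a coarsening of $\mu$.

Let $\mu(\lambda)$ be the label of $e_\lambda(z)|_{x=1}$. Then $\lambda\mapsto\mu(\lambda)$ is a bijection. At $z=0$ this eigenvector is a nonzero multiple of $\mathsf m_\lambda$, which involves $p_\lambda$. So $\lambda$ equals or coarsens $\mu(\lambda)$ for every $\lambda$. A bijection with this property is the identity. This proves the first formula.

By homogeneity, the limit $x\to\infty$ is the first-order term of $E^+_\lambda$ in $x+y$ along the line $x+y=0$. All quantum corrections are divisible by $x+y$, so $e_\lambda(z)=e_\lambda(0)+O(x+y)$. Hence the limit is the diagonal entry of $-\sum_kk\varphi_k\alpha_{-k}\alpha_k$ at $s_\lambda$. By the Murnaghan–Nakayama rule, $\langle\alpha_ks_\lambda,\alpha_ks_\lambda\rangle$ is the number of removable rim hooks of length $k$. This number is $h_k(\lambda)$. ∎

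**Proposition 8.2.** Let $\mathcal S=\mathbb C[x][[z]]$. The characteristic polynomial $\chi(Y)=\prod_\lambda(Y-E_\lambda)\in\mathcal S[Y]$ is irreducible over $\operatorname{Frac}\mathcal S$. If $\lambda,\mu$ are partitions of $m$ with $E_\lambda-E_\mu\in\mathcal S$, then $\lambda=\mu$.

*Proof.* Assume $m\geq1$. The $E_\lambda$ are distinct by Lemma 8.1. Let $\Gamma$ be the set of partitions indexing the roots of a nonconstant monic factor of $\chi$.

The ring $\mathcal S$ is normal, so this factor has coefficients in $\mathcal S$. Hence every $z$-coefficient of $\sum_{\lambda\in\Gamma}E^+_\lambda$ is a polynomial in $x$. By Lemma 8.1 it is bounded at infinity, so it is constant. Compare its values at $x=1$ and $x=\infty$. Since the $\varphi_k$ are linearly independent,
$$\sum_{\lambda\in\Gamma}h_k(\lambda)=k\sum_{\lambda\in\Gamma}m_k(\lambda)\qquad\text{for all }k.$$

Take $k$ to be the largest hook length that occurs in $\Gamma$. Then some $\lambda\in\Gamma$ has a part equal to $k$. Its largest hook has length $\lambda_1+\ell(\lambda)-1\le k$, so $\lambda=(m)$. Thus every nonconstant factor has the simple root $E_{(m)}$, and $\chi$ is irreducible.

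If $E_\lambda-E_\mu=g\in\mathcal S$, then $\chi(Y+g)$ and $\chi(Y)$ are monic irreducible polynomials with a common root. They are equal, so $g=0$ and $\lambda=\mu$. ∎

### 8.2. Proof of Theorem C(2)

The divisors of $\mathrm{Hilb}^m(\mathcal A_n)$ are $D$ and $(1,\omega_1),\dots,(1,\omega_n)$, where the $\omega_i$ are dual to the exceptional curves. Their Kähler variables are $q,s_1,\dots,s_n$.

Normalize $t_1+t_2=1$ and put $x=(n+1)t_1$. The fixed points $o_0,\dots,o_n$ of $\mathcal A_n$ have tangent weights $(x-k,\,1-x+k)$ for $k=0,\dots,n$. Localization identifies the Fock space of $\mathcal A_n$ with the tensor product of the Fock spaces of these charts.

We use the formulas of [MOb, Theorem 2.1 and Corollary 2.2]. The divisor operators are rational in $(q,s)$ and regular along $s=0$ for generic $q$. At $s=0$:

- the operator of $D$ is the sum of the operators $M$ of the charts;
- each $(1,\omega_i)$ acts by classical multiplication.

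It suffices to show that the joint eigenvalues at $s=0$ are distinct. They are indexed by tuples $(\lambda^0,\dots,\lambda^n)$ of partitions of total size $m$, and they equal
$$\sum_kE_{\lambda^k}(x-k;z)\ \text{ for }D,\qquad\sum_k|\lambda^k|\;\omega_i|_{o_k}\ \text{ for }(1,\omega_i).$$

Suppose $(\lambda^k)$ and $(\mu^k)$ have the same joint eigenvalue. We have $\omega_i|_{o_k}-\omega_i|_{o_{k-1}}=\pm\delta_{ik}(x-k)$. So the eigenvalue of $(1,\omega_i)$ determines $\sum_{k\ge i}|\lambda^k|$. Hence $|\lambda^k|=|\mu^k|$ for all $k$.

The eigenvalue of $D$ gives
$$\sum_k\big(E_{\lambda^k}-E_{\mu^k}\big)(x-k;z)=0.$$
The $z$-coefficients of the $k$-th summand have finite poles only in $(k,k+1)$. These intervals are disjoint, so no summand has a finite pole. Thus $E_{\lambda^k}-E_{\mu^k}\in\mathcal S$. Proposition 8.2 gives $\lambda^k=\mu^k$ for every $k$. ∎
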